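\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\eqdef}{\stackrel{\text{def}}{=}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dbar}{\bar{\partial}}
\numberwithin{equation}{section}
\allowdisplaybreaks[4]

\begin{document}

\title{\bf Solvability of the Korteweg-de Vries Equation\\
with Arbitrary Smooth Initial Data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine, in the framework of Weyl's theory of the Schr\"odinger
operator, all the real smooth initial data for which the Korteweg-de Vries
equation has a smooth solution on a given time interval. No growth
condition is imposed on the data or on the solution. The criterion consists
of two independent conditions, one on the negative part of the spectral
measure of the left half line and one on the high energy part of that of
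the right half line. The solutions are constructed from rapidly decreasing
ones by a continuous analogue of the multiple Darboux transformations.
Sharp bounds on the lifespan follow. In particular, the harmonic oscillator
potential is not the initial value of any solution.
\end{abstract}

\section{Introduction}
\label{sec:intro}

This paper is concerned with the Cauchy problem for the Korteweg-de Vries
(KdV) equation,
\begin{equation}
  q_t=6qq_x-q_{xxx},\qquad q(x,0)=q_0(x),
  \label{kdv}
\end{equation}
when nothing is assumed about the behaviour at infinity. The initial value
$q_0$ is any real function in $C^{\infty}(\mathbb{R})$. By a {\em solution
on $[0,T)$}, $0<T\le\infty$, we mean any real $C^{\infty}$ function on
$\mathbb{R}\times[0,T)$ satisfying \eqref{kdv}. We ask for which $q_0$ and
$T$ such a solution exists.

The problem of extending the theory beyond decaying and periodic data has
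been raised by Marchenko \cite{mar}, Zakharov and others; see \cite{ryb}
for an account. Solutions are known for certain classes of data of sublinear
growth \cite{men,kpst}, for polynomials of odd degree with one sign of the
leading coefficient \cite{kpv} and for small quasi-periodic data \cite{dg}.
Rybkin \cite{ryb} treated data which decay at $+\infty$ and are essentially
arbitrary, but bounded below, at $-\infty$. Bounded solutions are unique
\cite{ckv}, and Wang \cite{wang} has recently proved global existence for
all data which are bounded together with all their derivatives.
The work closest to the present one is that of Kotani \cite{kot}. Building
on \cite{sw}, he constructed the KdV flow for Schr\"odinger operators which
are bounded below and whose two Weyl functions have asymptotic expansions
along curves approaching the positive axis.
All these existence results give sufficient conditions. To our knowledge,
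no necessary and sufficient condition has been obtained.

Here we present such a condition. Let $\rho_-$ and $\rho_+$ be spectral
measures of $-\partial_x^2+q_0$ on the left and right half lines.
A solution on $[0,T)$ exists exactly when the integral of
$e^{8t|s|^{3/2}}$ over the negative part of $\rho_-$ is finite for $t<T$,
and the integral of $e^{8its^{3/2}}$ over the positive part of $\rho_+$,
after a subtraction fixed by the Taylor series of $q_0$ at the origin, is a
smooth function of $t$ for $|t|<T$. (See \eqref{L}--\eqref{R} for the precise
statement.) In physical terms, the first condition prevents tall solitons
from arriving from $-\infty$, and the second prevents short waves arriving
from $+\infty$ from forming a singularity.

Darboux transformations are used in both directions of the proof.
For the necessity one has to know that the time evolution preserves the Weyl
solutions. This is familiar under assumptions at infinity
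\cite{ryb0}. We dispense with them by a double commutation \cite{gt},
which turns an arbitrarily fast growing quantity into a bounded one obeying
the same differential inequality. Behind this is the M\"obius invariance of
the Schwarzian KdV equation \cite{weiss}.
For the sufficiency we deform a rapidly decreasing solution by the
$\dbar$-dressing of Zakharov and Manakov \cite{zm}. As in \cite{kot,zhou},
the absence of singularities is derived from a positivity property.
The essential point is that forward evolution needs only the right Weyl
function near the positive axis and only the left one near the negative axis.
We consider smooth solutions only, and questions of low regularity are not
addressed.

The plan is as follows. In section two we recall the Weyl functions
(\S\,\ref{sec:lin}), introduce a reference system (\S\,\ref{sec:ref}), state
the main result (\S\,\ref{sec:req}) and prove the transport property of the
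Weyl solutions (\S\,\ref{sec:trans}). In section three the necessity is shown
in \S\,\ref{sec:nec} and the sufficiency in
\S\,\ref{sec:van}--\S\,\ref{sec:eom}. Growing initial data are discussed in
\S\,\ref{sec:ex}. Section four contains a summary and comments.
Some estimates from Fourier analysis and function theory are collected in
the Appendix.

\section{Formulation}
\label{sec:form}

\subsection{Linear system and Weyl functions}
\label{sec:lin}

The KdV equation is the compatibility condition of
\begin{equation}
  \psi_{xx}=(q-\lambda)\psi,\qquad
  \psi_t=(2q+4\lambda)\psi_x-q_x\psi.
  \label{lax}
\end{equation}
For $\Psi=(\psi,\psi_x)^{\rm T}$ these read $\Psi_x=U\Psi$, $\Psi_t=V\Psi$ with
\begin{equation}
  U=\begin{pmatrix}0&1\\q-\lambda&0\end{pmatrix},\qquad
  V=\begin{pmatrix}-q_x&2q+4\lambda\\
  (2q+4\lambda)(q-\lambda)-q_{xx}&q_x\end{pmatrix}.
\end{equation}
For a solution $q$, let $N(x,t,\lambda)$ be the fundamental matrix with
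$N(0,0,\lambda)=I$. It is entire in $\lambda$, real for real $\lambda$,
bounded by $Ce^{C|\lambda|^{3/2}}$, and $\det N=1$. We use the notation
\begin{equation}
  \lambda=k^2\ \ (\im k\ge0),\qquad z\eqdef k^3,\qquad
  \theta\eqdef kx+4k^3t.
\end{equation}
All the $O$-symbols refer to $|\lambda|\to\infty$ unless stated otherwise.
An estimate holds {\em non-tangentially} if it holds in every sector
$\varepsilon\le\arg\lambda\le\pi-\varepsilon$.

For $\im\lambda>0$ and a non-zero solution $\psi$ of the first equation in
\eqref{lax}, we put
\begin{equation}
  M\eqdef-\frac{\im(\bar{\psi}\psi_x)}{\im\lambda},\qquad M_x=|\psi|^2.
  \label{Mdef}
\end{equation}
Thus $M$ is strictly increasing in $x$. We call $\psi$ a {\em right Weyl
solution} if $M(+\infty)\le0$ and a {\em left Weyl solution} if
$M(-\infty)\ge0$. In either case $M$, and hence $\psi$, has no zeros.
A right (left) {\em Weyl function} $m_+$ ($m_-$) of $q_0$ is a holomorphic
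function on $\im\lambda>0$ such that the solution with
$\psi(0)=1$, $\psi_x(0)=\pm m_{\pm}(\lambda)$ is a right (left) Weyl solution
for every $\lambda$. By Weyl's theory \cite{cl} these functions exist, and
$m_{\pm}$ is unique if and only if $q_0$ is in the limit point case at
$\pm\infty$. Since $\im m_{\pm}>0$, there are positive measures $\rho_{\pm}$
and real polynomials $l_{\pm}$ of degree at most one such that
\begin{equation}
  m_{\pm}(\lambda)=l_{\pm}(\lambda)+\int\Bigl(\frac{1}{s-\lambda}
  -\frac{s}{1+s^2}\Bigr)d\rho_{\pm}(s),\qquad
  |m_{\pm}|\le C\,\frac{1+|\lambda|^2}{|\im\lambda|}.
  \label{herg}
\end{equation}
This formula also defines $m_{\pm}$ in the lower half plane.

\subsection{Reference system}
\label{sec:ref}

The Riccati equation $\hat m_x+\hat m^2=q-\lambda$ has a unique formal
solution
\begin{equation}
  \hat m(x,t,k)=ik+\frac{q}{2ik}+\frac{q_x}{4k^2}+\cdots,
\end{equation}
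whose coefficients are polynomials in $q,q_x,\ldots$. If $q$ is a solution,
then
\begin{equation}
  \hat m_t=V_{21}+2q_x\hat m-V_{12}\hat m^2,\qquad
  (2q+4\lambda)\hat m-q_x=4ik^3+O(k^{-1}).
  \label{mhat}
\end{equation}
Indeed, the difference $r$ of the two sides of the first equation satisfies
$r_x+2\hat mr=0$ by \eqref{kdv}, so it can have no leading term.

Take $a>0$ and a real function in $C_c^{\infty}(\mathbb{R})$ which equals
$q_0$ on $[-a,a]$. Let $q^0$ be the global Schwartz class solution with this
initial value \cite{tan}. We call it the {\em reference solution} and mark
the quantities belonging to it by a superscript $0$.
We need the following classical properties of its Jost solutions
\cite{dt,tan}. For large $|k|$, when normalised to $1$ at $(x,t)=(0,0)$, they
are solutions $e^{\pm i\theta}u_{\pm}$ of \eqref{lax}, holomorphic in
$\im k>0$, with
\begin{equation}
  \partial_x^j\partial_t^l(u_{\pm}-1)=O(k^{-1})\ \ (j,l\ge0),\qquad
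  \pm m^0_{\pm}(\lambda)\sim\hat m(0,0,\pm k).
  \label{jost}
\end{equation}
Here $\sim$ means an asymptotic expansion to all orders. Both relations are
uniform in $\im k\ge0$, and the first is locally uniform in $(x,t)$.
Since $q_0$ and $q^0(\cdot,0)$ agree on $[-a,a]$, we have the estimate
familiar from the local Borg-Marchenko theorem \cite{simon} (see Appendix),
\begin{equation}
  |m_{\pm}-m^0_{\pm}|\le C\,\frac{|k|^3e^{-2a\im k}}{\im\lambda}
  \qquad(\im\lambda>0,\ |\lambda|\text{ large}).
  \label{disc}
\end{equation}
In particular $m_{\pm}=ik+O(k^{-1})$ non-tangentially.

\subsection{Spectral requirements}
\label{sec:req}

For $0<T\le\infty$ we introduce a {\em left condition} and a
{\em right condition}:
\begin{align}
  &\int_{-\infty}^0e^{8t|s|^{3/2}}d\rho_-(s)<\infty
  \quad\text{for all }t<T,
  \label{L}\\
  &\Phi(t)\eqdef\int_1^{\infty}e^{8its^{3/2}}d(\rho_+-\rho_+^0)(s)
  \quad\text{is of class $C^{\infty}$ on }(-T,T).
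  \label{R}
\end{align}
The second integral is understood as a tempered distribution. By
\eqref{jost}, a change of the reference solution alters the density of
$\rho^0_+$ by $O(s^{-\infty})$, so \eqref{R} does not depend on this choice.
Our main result is the following.

\medskip
{\em Let $q_0\in C^{\infty}(\mathbb{R})$ be real and let $m_-$ be any of its
left Weyl functions. The problem \eqref{kdv} has a solution on $[0,T)$ if and
only if $m_-$ satisfies \eqref{L} and some right Weyl function $m_+$
satisfies \eqref{R}. In that case the solutions on $[0,T)$ are in one to one
correspondence with the right Weyl functions satisfying \eqref{R}.}

\medskip
Two facts about the right condition are proved in the Appendix. First,
\eqref{R} holds if and only if for every $t_1\in(0,T)$ there is a constant
$c$ such that
\begin{equation}
  |m_+-m_+^0|\le|\lambda|^{c}e^{-8t_1\im z}+O(|\lambda|^{-\infty})
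  \qquad\bigl(0<\arg\lambda\le\tfrac{\pi}{2},\ \im z\ge1\bigr).
  \label{R'}
\end{equation}
Second, let $n(r)\le\infty$ be the number of points of the support of
$\rho_+$ in $[1,r]$. Then \eqref{R} implies
\begin{equation}
  \liminf_{r\to\infty}\,r^{-3/2}n(r)\ge\frac{4T}{\pi}.
  \label{dens}
\end{equation}

\subsection{Transport of Weyl solutions}
\label{sec:trans}

Let $q$ be a solution on $[0,T)$ and $\psi\neq0$ a solution of \eqref{lax}
with $\im\lambda>0$. We claim that
\begin{equation}
  M(+\infty,t)\ \text{ and }\ M(-\infty,t)\ \text{ are non-decreasing in }t,
  \label{mono}
\end{equation}
infinite values being allowed. From \eqref{lax} we obtain
\begin{equation*}
  M_t=4|\psi_x|^2+(8\re\lambda-2q)|\psi|^2,\qquad
  M_{xxx}=2|\psi_x|^2+2(q-\re\lambda)|\psi|^2.
\end{equation*}
The potential drops out of the sum:
\begin{equation}
  \mathcal{L}M=6|\psi_x|^2,\qquad
  \mathcal{L}\eqdef\partial_t+\partial_x^3-6\re\lambda\,\partial_x.
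  \label{LM}
\end{equation}
Now we apply the transformation of double commutation type,
\begin{equation}
  \tilde\psi\eqdef\frac{\psi}{M+\gamma},\qquad
  \tilde M\eqdef-\frac{1}{M+\gamma},
\end{equation}
with a real constant $\gamma$. It preserves the form of \eqref{LM}:
\begin{equation}
  \mathcal{L}\tilde M=\frac{6|\psi_x|^2}{(M+\gamma)^2}
  -\frac{6M_xM_{xx}}{(M+\gamma)^3}+\frac{6M_x^3}{(M+\gamma)^4}
  =6|\tilde\psi_x|^2\ge0.
  \label{LMt}
\end{equation}
Given $0\le t_0<t_1<T$, choose $\gamma$ so that $M(0,t)+\gamma\ge1$ on
$[t_0,t_1]$. Then $\tilde M$ is increasing in $x$ and $|\tilde M|\le1$ for
$x\ge0$. Let $0\le\eta\in C_c^{\infty}(0,1)$ with $\int\eta=1$.
For $y>0$, \eqref{LMt} gives
\begin{equation*}
  \Bigl[\int\eta(x-y)\tilde M\,dx\Bigr]_{t_0}^{t_1}\ge
  \int_{t_0}^{t_1}\!\!\int(\eta'''-6\re\lambda\,\eta')(x-y)\,\tilde M\,dx\,dt.
\end{equation*}
As $y\to+\infty$ the right hand side tends to $0$ by dominated convergence.
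Hence $\tilde M(+\infty,t_1)\ge\tilde M(+\infty,t_0)$, which is the first half
of \eqref{mono}. For the second half we choose $M(0,t)+\gamma\le-1$, work on
$x\le0$ and let $y\to-\infty$.

Thus left Weyl solutions remain such forward in time, and right Weyl
solutions backward in time. Take $t_j\uparrow T$ and transport a holomorphic
family of right Weyl solutions of $q(\cdot,t_j)$ back to $t=0$. This gives
right Weyl functions of $q_0$. They take values in the Weyl discs of $[0,1]$,
so a subsequence converges locally uniformly to some $m_+$. The inequalities
$M(x,t)\le0$ pass to the limit. For this $m_+$ and any $m_-$, therefore,
\begin{equation}
  \psi_{\pm}\eqdef N_{11}\pm m_{\pm}N_{12}\quad
  \text{is a right (left) Weyl solution for all }t\in[0,T).
  \label{psipm}
\end{equation}

\section{Solvability of the Cauchy Problem}
\label{sec:main}

\subsection{Necessity of the spectral requirements}
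\label{sec:nec}

Let $q$ be a solution on $[0,T)$, let $m_{\pm}$ be as in \eqref{psipm} and fix
$t_1\in(0,T)$. We study the time evolution at $x=0$. Given $n\ge1$, let
$p_{\pm}(t)$ be sufficiently long partial sums of $\hat m(0,t,\pm k)$ and write
\begin{equation*}
  \Psi(0,t)=Y_1\begin{pmatrix}1\\p_+\end{pmatrix}
  +Y_2\begin{pmatrix}1\\p_-\end{pmatrix}.
\end{equation*}
By \eqref{mhat} the equation $\Psi_t=V\Psi$ becomes, uniformly on $[0,t_1]$,
\begin{equation}
  Y_t=\bigl(\text{diag}(\Lambda_+,\Lambda_-)+O(k^{-n})\bigr)Y,\qquad
  \Lambda_{\pm}=\pm4iz+O(k^{-1}).
  \label{diag}
\end{equation}

For the right condition, let $0<\arg\lambda\le\frac{\pi}{2}$, so that
$\im z>0$. Take $\psi=\psi_+$ and $m(t)=(\psi_x/\psi)(0,t)$. We have
$\im m(t)>0$ by \eqref{psipm}, whereas $\im p_-\le-\frac12|k|$ for large $|k|$.
Therefore
\begin{equation*}
  y\eqdef\frac{Y_2}{Y_1}=\frac{p_+-m}{m-p_-}=\frac{p_+-p_-}{m-p_-}-1
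\end{equation*}
is bounded uniformly in $t$ and $k$, and \eqref{diag} gives
$y_t=(-8iz+O(k^{-1}))y+O(k^{-n})$. Integrating backward from $t_1$ we find
\begin{equation*}
  |y(0)|\le C_n\bigl(e^{-8t_1\im z}+|k|^{-n}\bigr).
\end{equation*}
If $\im z\ge1$, then $\im\lambda\ge C^{-1}|k|^{-1}$ and
$|m_+-p_-(0)|\le C|k|^5$ by \eqref{herg}. Since
$p_+(0)-m_+=y(0)(m_+-p_-(0))$ and $p_+(0)-m_+^0=O(k^{-n})$, we obtain
\eqref{R'} with $c=3$, and hence \eqref{R}.

For the left condition, consider the sector
$|\arg\lambda-\pi|\le\frac{\pi}{6}$, where $\re(iz)\to+\infty$. By Gronwall's
inequality the propagator of \eqref{diag} from $0$ to $t_1$ is
$e^{4izt_1}(\text{diag}(1,0)+o(1))$ there. For $N=N(0,t_1,\lambda)$ this means
\begin{equation}
  N_{12}=\frac{e^{4izt_1}}{2ik}\bigl(1+o(1)\bigr),\qquad
  \frac{N_{22}}{N_{12}}=ik\bigl(1+o(1)\bigr).
\end{equation}
By Cauchy's estimate the second relation can be differentiated in a smaller
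sector. As $N_{22}/N_{12}$ is real on the negative axis, it follows that
$\im(N_{22}/N_{12})\ge\im\lambda/(4|k|)$ for $0<\im\lambda\le1$ and
$-\re\lambda$ large. Let $m_1$ be the value of $\psi_x/\psi$ for $\psi=\psi_-$
at $(0,t_1)$. Then $\im m_1<0$ by \eqref{psipm}, and $\det N=1$ gives
\begin{equation}
  \Bigl|m_--\frac{N_{11}}{N_{12}}\Bigr|
  =\frac{1}{|N_{12}|^2\,|N_{22}/N_{12}-m_1|}
  \le C\,\frac{|k|^3e^{8t_1\im z}}{|\im\lambda|}.
\end{equation}
The same bound holds for $-1\le\im\lambda<0$ by reflection. For large negative
$s_0$, multiply $m_--N_{11}/N_{12}$ by $1-(\lambda-s_0)^2$ and integrate over
the circle $|\lambda-s_0|=1$. On this circle the multiplier has modulus
$2|\im\lambda|$, and inside it $N_{11}/N_{12}$ is holomorphic. Using
\eqref{herg} we arrive at
\begin{equation*}
  \int_{|s-s_0|<1}\bigl(1-(s-s_0)^2\bigr)d\rho_-(s)
  \le C\exp\bigl(-8t_1|s_0|^{3/2}+C|s_0|^{1/2}\bigr).
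\end{equation*}
Since $t_1<T$ is arbitrary, this proves \eqref{L}.

\subsection{A vanishing property}
\label{sec:van}

From here to the end of \S\,\ref{sec:eom} we assume that Weyl functions
$m_{\pm}$ of $q_0$ satisfy \eqref{L} and \eqref{R}. A pair $(f,g)$ of entire
functions of $\lambda$ is called {\em regular} if both are real on the real
axis and bounded by $Ce^{C|\lambda|^{3/2}}$. We show that for $x\in\mathbb{R}$,
$0<t<T$ and a regular pair,
\begin{equation}
  f\pm m_{\pm}g=e^{\pm i\theta}O(k^{-1})\ \text{ non-tangentially (both signs)}
  \quad\Longrightarrow\quad f=g=0.
  \label{van}
\end{equation}

Let us introduce
\begin{equation}
  G\eqdef-\frac{(f+m_+g)(f-m_-g)}{m_++m_-}=(f,g)\,\mathcal{M}\,(f,g)^{\rm T},
\end{equation}
where the symmetric matrix $\mathcal{M}(\lambda)$ is the Weyl matrix of the
whole line. It has non-negative imaginary part in the upper half plane,
because for real constants $f$ and $g\neq0$ both terms of
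$-1/G=(fg-g^2m_-)^{-1}-(fg+g^2m_+)^{-1}$ have positive imaginary part.
So $\mathcal{M}$ has a representation of the form \eqref{herg} with a positive
semi-definite matrix measure $\mathcal{P}$, and
$d\nu\eqdef(f,g)\,d\mathcal{P}\,(f,g)^{\rm T}$ is a positive measure.

Let $\Gamma$ consist of the rays $i+re^{5\pi i/6}$ and $i+re^{\pi i/6}$
($r\ge0$), and let $\bar\Gamma$ be its mirror image, both oriented from left
to right. Between them the factor $e^{-\varepsilon\lambda^2}$ suppresses the
growth of $f$ and $g$. For $\lambda_0$ above $\Gamma$, the representation of
$\mathcal{M}$ and Cauchy's formula give
\begin{equation}
  \frac{1}{2\pi i}\Bigl(\int_{\Gamma}-\int_{\bar\Gamma}\Bigr)
  \frac{e^{-\varepsilon\lambda^2}G(\lambda)}{\lambda-\lambda_0}\,d\lambda
  =\int\frac{e^{-\varepsilon s^2}}{s-\lambda_0}\,d\nu(s).
  \label{Grep}
\end{equation}
By hypothesis $G=O(|\lambda|^{-3/2})$ on and above $\Gamma$, and likewise on
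and below $\bar\Gamma$. Hence the left hand side tends to $G(\lambda_0)$ as
$\varepsilon\downarrow0$. Taking $\lambda_0=iy$ and using monotone convergence,
we get
\begin{equation*}
  \int\frac{y^2}{s^2+y^2}\,d\nu(s)=y\im G(iy)\to0\qquad(y\to\infty).
\end{equation*}
Thus $\nu=0$, and \eqref{Grep} shows $G\equiv0$. So either $f=m_-g$ or
$f=-m_+g$, and it remains to prove $g=0$.

Suppose $f=m_-g$. Then $(m_++m_-)g=e^{i\theta}O(k^{-1})$. Since $t>0$, we have
$|g|\le Ce^{-c|\lambda|^{3/2}}$ with $c>0$ on the rays
$\arg\lambda=\pm\frac{\pi}{6},\pm\frac{\pi}{2}$. By the Phragm\'en-Lindel\"of
principle $g$ is bounded in the right half plane. Its decay on the imaginary
axis gives $\int(1+y^2)^{-1}\log|g(iy)|\,dy=-\infty$, so $g=0$.

Suppose $f=-m_+g$ and $g\neq0$. Then $m_+$ is meromorphic and the support of
$\rho_+$ consists of zeros of $g$. From $(m_++m_-)g=e^{-i\theta}O(k^{-1})$ we
have
\begin{equation*}
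  \limsup_{r\to\infty}\,r^{-3/2}\log|g(re^{\pm i\alpha})|
  \le4t\sin\tfrac{3\alpha}{2}\qquad(0<\alpha<\pi).
\end{equation*}
As $r^{-3/2}\log|g|$ is bounded above for $r\ge1$, Jensen's formula and
Fatou's lemma give
\begin{equation*}
  \limsup_{r\to\infty}\,r^{-3/2}\int_1^r\frac{n(s)}{s}\,ds
  \le\frac{4t}{\pi}\int_0^{\pi}\sin\tfrac{3\alpha}{2}\,d\alpha
  =\frac{8t}{3\pi}.
\end{equation*}
By \eqref{dens} the left hand side is at least $8T/(3\pi)$. This contradicts
$t<T$, and \eqref{van} is proved.

\subsection{Dressing of the reference system}
\label{sec:dress}

We fix $a>0$ and $t_1\in(0,T)$, and construct a solution on the rectangle
$Q\eqdef(-a,a)\times[0,t_1)$. The first step is to replace $m_{\pm}$ by
smooth functions $\mu_{\pm}$ which agree with $m^0_{\pm}$ near the positive
axis and in a large disc $|\lambda|\le R$.

Bound the last term of \eqref{R'} by $\epsilon(|\lambda|)$, where
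$\epsilon(r)=O(r^{-\infty})$ is positive and decreasing. By mollifying
$\min\{\sqrt r,-(8t_1)^{-1}\log\epsilon(r)\}$ over $[r-1,r]$ we get a smooth
function $h(r)$ such that, for large $r$,
\begin{equation}
  h(r)\le\sqrt r,\quad |h'(r)|\le C\sqrt r,\quad
  \epsilon(r)\le e^{-8t_1h(r)},\quad h(r)/\log r\to\infty.
  \label{h}
\end{equation}
Next, with $w(\lambda)\eqdef e^{-8it_1z}$, which equals
$e^{-8t_1|\lambda|^{3/2}}$ on the negative axis, we put
\begin{equation}
  \delta(\lambda)\eqdef\int_{-\infty}^{-1}\frac{w(\lambda)}{w(s)}\,
  \frac{d\rho_-(s)}{s-\lambda},\qquad
  |\delta|\le C\,\frac{e^{8t_1\im z}}{|\im\lambda|}.
  \label{delta}
\end{equation}
The integral converges by \eqref{L}, and $m_--\delta$ is holomorphic across
$(-\infty,-1)$. We define
\begin{equation}
  \mu_+\eqdef m_+^0+\chi_+(m_+-m_+^0),\qquad
  \mu_-\eqdef m_-^0+\chi_-(m_--\chi_0\delta-m_-^0).
\end{equation}
The cutoff functions $\chi_{\pm}$, $\chi_0$ are smooth, take values in
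$[0,1]$, are invariant under $\lambda\to\bar\lambda$ and have polynomially
bounded gradients. We take $\chi_0=1$ for $|\im\lambda|\le1$ and $\chi_0=0$
for $|\im\lambda|\ge2$. The functions $\chi_{\pm}$ vanish for
$|\lambda|\le R+1$, and for $|\lambda|\ge R+2$ in the upper half plane they
satisfy
\begin{align*}
  \arg\lambda\le\tfrac{\pi}{2}:\quad
  &\chi_+=0\ \text{ if }\im z\le h(|\lambda|),&
  &\chi_+=1\ \text{ if }\im z\ge h(|\lambda|)+1,\\
  \arg\lambda\ge\tfrac{\pi}{2}:\quad
  &\chi_+=0\ \text{ if }\arg\lambda\ge\tfrac{5\pi}{6},&
  &\chi_+=1\ \text{ if }\arg\lambda\le\tfrac{3\pi}{4},\\
  \text{all }\arg\lambda:\quad
  &\chi_-=0\ \text{ if }\arg\lambda\le\tfrac{\pi}{3},&
  &\chi_-=1\ \text{ if }\arg\lambda\ge\tfrac{\pi}{2}.
\end{align*}

These functions have two properties:
\begin{align}
  &(\mu_{\pm}-m^0_{\pm})\,e^{2a'\im k}=O(|\lambda|^{-\infty})
  \quad\text{for every }a'<a,
  \label{mu1}\\
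  &\dbar\mu_{\pm},\ \ e^{\mp2i\theta}\,\dbar\mu_{\pm}=O(|\lambda|^{-\infty})
  \quad\text{locally uniformly in }Q,
  \label{mu2}
\end{align}
where $\dbar=\partial/\partial\bar\lambda$. It suffices to check them in the
upper half plane. On the part of the support of $\chi_+$ with
$\arg\lambda\le\frac{\pi}{2}$, \eqref{R'} and \eqref{h} give
\begin{equation}
  |m_+-m_+^0|\le2|\lambda|^ce^{-8t_1h(|\lambda|)}=O(|\lambda|^{-\infty}).
  \label{small}
\end{equation}
A weighted geometric mean of this and \eqref{disc} yields \eqref{mu1} there.
In the sector $|\arg\lambda-\pi|\le\frac{\pi}{6}$, $|\lambda|\ge R$, the
function $m_--\delta-m_-^0$ is holomorphic, and polynomially bounded by
\eqref{sub}. On the boundary rays it satisfies the bound \eqref{mu1}, by
\eqref{disc} and \eqref{delta}, so it does inside by the
Phragm\'en-Lindel\"of principle. The remaining term $(1-\chi_0)\delta$ is
covered by \eqref{delta}. In the other directions \eqref{mu1} follows from
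\eqref{disc} directly.

As for \eqref{mu2}, note that $|e^{-2i\theta}|=e^{2x\im k+8t\im z}$.
For large $|\lambda|$ there are four zones to consider.
\begin{enumerate}
\item[(i)] For $\dbar\mu_+$ in $h\le\im z\le h+1$, $\im k$ is bounded.
By \eqref{small} both quantities are at most $|\lambda|^Ce^{-8(t_1-t)h}$.
\item[(ii)] For $\dbar\mu_+$ in
$\frac{3\pi}{4}\le\arg\lambda\le\frac{5\pi}{6}$, we have $\im z<0$.
By \eqref{disc} they are at most $|\lambda|^Ce^{-2(a-|x|)\im k}$.
\item[(iii)] For $\dbar\mu_-$ in
$\frac{\pi}{3}\le\arg\lambda\le\frac{\pi}{2}$, we have $\im z>0$ and the same
bound results.
\item[(iv)] For $\dbar\mu_-$ in $1\le\im\lambda\le2$, $\re\lambda<0$,
\eqref{delta} gives the bound $|\lambda|^Ce^{2a|k|-8(t_1-t)|\im z|}$.
\end{enumerate}
This proves \eqref{mu2}.

By \eqref{mu1} we can take $R$ so large that
$|\mu_++\mu_-|\ge|k|$ and $|m^0_++m^0_-|\ge|k|$ for $|\lambda|\ge R$. We put
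\begin{equation}
  S\eqdef\begin{pmatrix}1&1\\ \mu_+&-\mu_-\end{pmatrix},\quad
  S^0\eqdef\begin{pmatrix}1&1\\ m^0_+&-m^0_-\end{pmatrix},\quad
  J\eqdef S(S^0)^{-1}.
\end{equation}
Setting $J=I$ on the positive axis and on $|\lambda|\le R$, we get a smooth
invertible matrix on the whole plane, with $J\to I$ at infinity and
$J(\bar\lambda)=\overline{J(\lambda)}$. Write
$N^0S^0=Fe^{i\theta\sigma_3}$, $\sigma_3=\text{diag}(1,-1)$. By \eqref{jost}
the first row of $F$ is $(u_+,u_-)$ and its second row is $O(k)$. The
$(x,t)$-derivatives of $F^{\pm1}$ are polynomially bounded. The datum of the
dressing is
\begin{equation}
  A\eqdef N^0J^{-1}(\dbar J)(N^0)^{-1}
  =\frac{1}{\mu_++\mu_-}\,F
  \begin{pmatrix}\dbar\mu_+&-e^{2i\theta}\dbar\mu_-\\
  -e^{-2i\theta}\dbar\mu_+&\dbar\mu_-\end{pmatrix}F^{-1}.
\end{equation}
By \eqref{mu2}, $A$ and all its $(x,t)$-derivatives are
$O(|\lambda|^{-\infty})$, locally uniformly in $Q$. We consider the equation
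\begin{equation}
  E=I+\mathcal{K}E,\qquad
  (\mathcal{K}E)(\lambda)\eqdef\frac{1}{\pi}\int_{\mathbb{C}}
  \frac{E(\zeta)A(\zeta)}{\lambda-\zeta}\,d^2\zeta,
  \label{E}
\end{equation}
which is equivalent to $\dbar E=EA$ with $E\to I$ at infinity.
The operator $\mathcal{K}$ acts on each row separately. It is compact on the
space of bounded continuous row vectors and depends smoothly on $(x,t)\in Q$.
We show that $1-\mathcal{K}$ is injective, hence invertible, at every point of
$Q$. Let $v=\mathcal{K}v$, so that $\dbar v=vA$ and $v=O(\lambda^{-1})$.

For $t=0$, the invertible matrix $E_0\eqdef N^0J(N^0)^{-1}$ satisfies
$\dbar E_0=E_0A$. Since $N^0(x,0)=O(ke^{|x|\im k})$, \eqref{mu1} gives
\begin{equation}
  E_0=I+O(|\lambda|^{-\infty}).
  \label{E0}
\end{equation}
Then $vE_0^{-1}$ is entire and tends to zero, so $v=0$. Moreover $E=E_0$.

For $t>0$ we may assume $v(\bar\lambda)=\overline{v(\lambda)}$, because $A$ has
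this symmetry. The row $(f,g)\eqdef vN^0J^{-1}$ is annihilated by $\dbar$, so
it is a regular pair. From $(f,g)S=vFe^{i\theta\sigma_3}$ we have
\begin{equation}
  f\pm\mu_{\pm}g=e^{\pm i\theta}O(k^{-1}),\qquad g=O(e^{|\im\theta|}).
  \label{fg}
\end{equation}
In a non-tangential sector we can replace $\mu_{\pm}$ by $m_{\pm}$ here.
Indeed $m_{\pm}-\mu_{\pm}=O(|\lambda|^{-\infty})$ in such a sector. For large
$|\lambda|$, $m_+-\mu_+$ vanishes unless $\arg\lambda\ge\frac{3\pi}{4}$, where
$\im\theta<0$, and $m_--\mu_-$ vanishes unless $\arg\lambda\le\frac{\pi}{2}$,
where $\im\theta>0$. Now \eqref{van} shows $v=0$.

Thus \eqref{E} has a unique solution, and it is smooth on $Q$ up to $t=0$.
It satisfies $E(\bar\lambda)=\overline{E(\lambda)}$. Expanding the kernel in
\eqref{E} we obtain an asymptotic series
\begin{equation}
  E\sim I+E_1\lambda^{-1}+E_2\lambda^{-2}+\cdots
  \label{Eexp}
\end{equation}
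with real smooth coefficients, which may be differentiated in $x$ and $t$.

\subsection{Equation of motion and the set of solutions}
\label{sec:eom}

The dressed matrix $\tilde N\eqdef EN^0J^{-1}$ is entire in $\lambda$. Its
determinant tends to $1$ and is therefore equal to $1$. The matrices
\begin{equation*}
  \tilde N_x\tilde N^{-1}=E_xE^{-1}+EU^0E^{-1},\qquad
  \tilde N_t\tilde N^{-1}=E_tE^{-1}+EV^0E^{-1}
\end{equation*}
are entire, hence polynomials by \eqref{Eexp}. With $\beta\eqdef(E_1)_{12}$ and
$p\eqdef q^0+(E_1)_{11}-(E_1)_{22}$ we find
\begin{equation}
  \tilde N_x\tilde N^{-1}=\begin{pmatrix}-\beta&1\\p-\lambda&\beta\end{pmatrix},
  \qquad(\tilde N_t\tilde N^{-1})_{12}=4\lambda+b,
\end{equation}
for some function $b(x,t)$. The term of order $\lambda^2$ in $V^0$ contributes
only to $b$, since $E_{12}$ and $(E^{-1})_{12}$ are $O(\lambda^{-1})$.
Let us define
\begin{equation}
  q\eqdef p+\beta^2-\beta_x,\qquad
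  N\eqdef\begin{pmatrix}1&0\\-\beta&1\end{pmatrix}\tilde N,
  \label{qdef}
\end{equation}
and denote the first row of $N$ by $(f,g)$. Then $N_x=UN$ with this $q$.
The matrix $N_tN^{-1}$ is traceless with $(1,2)$ entry $4\lambda+b$, and
$N_{xt}=N_{tx}$ forces its $(1,1)$ entry to be $-\frac12b_x$. So $f$ and $g$
satisfy
\begin{equation*}
  \psi_{xx}=(q-\lambda)\psi,\qquad
  \psi_t=(4\lambda+b)\psi_x-\tfrac12b_x\psi.
\end{equation*}
We apply this to $\psi=f+\mu_+g=e^{i\theta}u$, where $u=(EF)_{11}$. By
\eqref{jost} and \eqref{Eexp}, $u-1$ and its derivatives are $O(k^{-1})$.
The two equations become
\begin{equation*}
  2iku_x=q+O(k^{-1}),\qquad 4k^2u_x+ikb=O(1),
\end{equation*}
and hence $b=2q$. Thus $N$ is a fundamental matrix of \eqref{lax}, and the real
smooth function $q$ satisfies the KdV equation on $Q$. At $t=0$ we have $E_1=0$
by \eqref{E0}, so $q(x,0)=q_0(x)$ for $|x|<a$ and $N(0,0,\lambda)=I$.

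For $t>0$, the argument following \eqref{fg} shows that the regular pair
$(f,g)$ satisfies
\begin{equation}
  f\pm m_{\pm}g=e^{\pm i\theta}\bigl(1+O(k^{-1})\bigr)
  \quad\text{non-tangentially}.
  \label{BA}
\end{equation}
By \eqref{van} there is at most one such pair. Therefore $f$, $g$ and $q$
do not depend on $a$, $t_1$, the reference solution or the cutoff functions.
Letting $a\to\infty$ and $t_1\to T$, we obtain a solution $q[m_+]$ on $[0,T)$.
This proves the sufficiency.

It remains to show that $m_+\mapsto q[m_+]$ is a bijection. Let $q$ be any
solution and let $\psi_{\pm}$ be as in \eqref{psipm}. We apply
\eqref{jost}--\eqref{disc} to $q(\cdot,t)$ with the origin moved to $x$. The
constants depend only on local bounds for finitely many derivatives of $q$.
So $\psi_{\pm,x}/\psi_{\pm}\sim\hat m(x,t,\pm k)$ non-tangentially and locally
uniformly in $(x,t)$. By \eqref{lax} and \eqref{mhat}, the $x$- and
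$t$-derivatives of $\log\psi_{\pm}\mp i\theta$ are $O(k^{-1})$. Hence
$(N_{11},N_{12})$ satisfies \eqref{BA} and $q=q[m_+]$.
If $q[m_+]=q[m_+']$, then \eqref{BA} holds for $m_+$ and $m_+'$ with the same
pair. On the positive imaginary axis $g=-e^{-i\theta}(1+o(1))/(2ik)$, so
$m_+-m_+'=O(e^{-c|\lambda|^{3/2}})$ with $c>0$. The bounded holomorphic
function $(m_++i)^{-1}-(m_+'+i)^{-1}$ then decays faster than any exponential
along this axis and must vanish. The proof of the main result is complete.

\subsection{Growing initial data}
\label{sec:ex}

{\em The right condition depends only on the behaviour of $q_0$ near $+\infty$,
and the left condition only on that near $-\infty$.} To see this, apply the
main result with the origin at two different points, after cutting off $q_0$
smoothly to the left of both. The left condition is then trivial at both
points, so the two right conditions are equivalent to the same solvability
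statement. The left condition is treated by cutting off on the right.

Let us start with the right end. {\em If
$\liminf_{x\to+\infty}q_0(x)/x\ge c>0$, there is no solution on $[0,T)$ with}
\begin{equation}
  T>\frac{1}{6c}.
  \label{life}
\end{equation}
Indeed, for $0<c'<c$ we have $q_0\ge c'x-C$ on $x\ge0$. This is a limit point
case and $\rho_+$ is carried by the Dirichlet eigenvalues. Comparison with the
Airy operator gives $n(r)\le(\frac{2}{3\pi c'}+o(1))r^{3/2}$, and \eqref{dens}
yields $T\le1/(6c')$. The solution $cx/(1-6ct)$ shows that the bound is sharp.
If $q_0(x)/x\to+\infty$, there is no solution for any $T>0$.

For the left end we take the Weyl function of a self-adjoint Dirichlet operator
$H=-\partial_x^2+q_0(-x)$ on $x>0$. Let $\phi(x,s)$ solve $H\phi=s\phi$ with
$\phi(0)=0$, $\phi'(0)=1$. The map
$\eta\mapsto\tilde\eta(s)=\int\eta(x)\phi(x,s)dx$ is unitary onto
$L^2(\rho_-)$ and diagonalises $H$ \cite{cl}.

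{\em If $q_0(x)\ge-c|x|-C$ for $x\le0$, with $c>0$, then \eqref{L} holds with
$T=1/(6c)$.} For large $\kappa$ let $\eta$ be the indicator function of
$[0,X]$, $X=(\kappa^2-C)/c$. For $s\le-\kappa^2$, $\phi$ dominates on this
interval the solution of $\phi''=c(X-x)\phi$ with the same initial values.
The asymptotics of the Airy functions give
$\tilde\eta(s)\ge\exp((\frac{2}{3c}+o(1))\kappa^3)$. By Parseval's identity,
\begin{equation}
  \rho_-\bigl((-\infty,-\kappa^2]\bigr)
  \le\exp\bigl(-(\tfrac{4}{3c}+o(1))\kappa^3\bigr),
\end{equation}
which proves the assertion.

{\em If $-C|x|^{d}\le q_0(x)\le-c|x|^{d}$ near $-\infty$, with $c>0$ and $d>1$,
then \eqref{L} fails for every $T>0$.} Let $\eta$ be a fixed normalised function
in $C_c^{\infty}(0,1)$ translated by a large $X$. Then
$\int s|\tilde\eta|^2d\rho_-=(\eta,H\eta)\le-\frac34cX^d$, and so
\begin{equation}
  \int_{s\le-cX^d/2}|s|\,|\tilde\eta(s)|^2d\rho_-(s)\ge\tfrac14cX^d.
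\end{equation}
In this range $|q_0(-x)-s|\le C|s|$ on $[0,X+1]$, whence
$|\tilde\eta(s)|\le\exp(C|s|^{1/2+1/d})$. As $\frac12+\frac1d<\frac32$,
condition \eqref{L} would make the integral tend to zero as $X\to\infty$.

These statements give both existence and non-existence results.
Suppose that $q_0$ agrees near $+\infty$ with the initial value of a solution
on $[0,\infty)$. By \cite{wang}, any function which is bounded with all its
derivatives is such an initial value. Suppose also that
$q_0(x)\ge-o(|x|)$ as $x\to-\infty$. Then \eqref{kdv} has a solution on
$[0,\infty)$, however fast $q_0$ grows upward or oscillates on the left.
On the other hand, {\em a polynomial of degree at least two is not the initial
value of any solution, unless its degree is odd and its leading coefficient is
negative.} The remaining case is the one solved in \cite{kpv}. In particular,
neither $x^2$ nor $-x^2$ can be evolved for any positive time.

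\section{Summary and Comments}
\label{sec:summary}

The real smooth initial data for which the KdV equation has a smooth solution
on $[0,T)$ are characterised by \eqref{L} and \eqref{R}, without any
assumption at infinity. When the solution exists, it is given by
\eqref{qdef} in terms of the linear Fredholm equation \eqref{E}.
In the limit point case at $+\infty$ the maximal lifespan is the smaller of two
numbers: the abscissa of convergence of the integral \eqref{L}, and the
distance from the origin to the singular support of $\Phi$.
The backward problem is covered by the symmetry $(x,t)\to(-x,-t)$, which
exchanges the roles of $\rho_+$ and $\rho_-$.

The criterion is a spectral one, and checking \eqref{R} for a given class of
potentials is a separate problem of direct spectral theory. For data with
bounded derivatives, for example, we have not verified it independently.
It follows with $T=\infty$ from \cite{wang} and \S\,\ref{sec:nec}.

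For the higher equations of the KdV hierarchy the phase $k^3$ is replaced by
$k^{2n+1}$, and analogous conditions suggest themselves. Our proof of
\eqref{mono}, however, rests on the identity \eqref{LM}, which is special to the
third order flow. We leave this extension open.

\appendix
\section{Several Estimates}
\label{sec:app}

First we prove \eqref{disc}. Both $m_+$ and $m_+^0$ lie in the Weyl disc of the
interval $[0,a]$, whose diameter is $(\im\lambda\int_0^a|\phi|^2dx)^{-1}$
\cite{cl}. Here
$\phi=k^{-1}\sin kx+O(k^{-2}e^{x\im k})$ is the Dirichlet solution.
The part $a-|k|^{-1}\le x\le a$ of the integral is at least
$C^{-1}|k|^{-3}e^{2a\im k}$. The left half line is treated in the same way.

Next, if $W$ is holomorphic on a closed disc of radius one with centre
$\lambda_0$, then
\begin{equation}
  |W(\lambda)|\le B\,|\im\lambda|^{-j}\ \text{ on the disc}
  \quad\Longrightarrow\quad|W(\lambda_0)|\le C_jB.
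  \label{sub}
\end{equation}
This follows from the subharmonicity of $\log|W|$, because the mean of
$-\log|\im\lambda|$ over such discs is bounded above.

We turn to the equivalence of \eqref{R} and \eqref{R'}. Let $\sigma$ be the
image under $s\mapsto\xi=s^{3/2}$ of the restriction of $\rho_+-\rho^0_+$ to
$[1,\infty)$. Then $\int\xi^{-2}d|\sigma|<\infty$, and
$\hat\sigma(\tau)\eqdef\int e^{-i\tau\xi}d\sigma(\xi)=\Phi(-\tau/8)$.
Condition \eqref{R} is equivalent to
\begin{equation}
  \int\varphi(\xi-y)\,d\sigma(\xi)=O(y^{-\infty})\qquad(y\to+\infty)
  \label{equi}
\end{equation}
for every real Schwartz function $\varphi$ whose Fourier transform has compact
support in $(-8T,8T)$. (The decay for $y\to-\infty$ is automatic.)
For $|\arg z|\le\frac{3\pi}{4}$, $z\notin\mathbb{R}$, put
\begin{equation}
  D(z)\eqdef\tfrac23z^{-1/3}(m_+-m_+^0)(z^{2/3}).
\end{equation}
Near each point of $(1,\infty)$, $D$ differs by a holomorphic function from the
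Cauchy transform $\int(\xi-z)^{-1}d\sigma(\xi)$ of a compact piece of $\sigma$.

Assume \eqref{R'}. Let the Fourier transform of $\varphi$ be supported in
$[-8t_2,8t_2]$ and take $t_2<t_1<T$. Choose $\xi_0>1$ at which $D$ has a finite
non-tangential limit. Given $L>0$, let the contour $\mathcal{C}$ run vertically
from $\xi_0$ to $\xi_0+iL\log y$ and then horizontally to the right. By the
Stieltjes inversion formula and Cauchy's theorem,
\begin{equation*}
  \int_{\xi_0}^{\infty}\varphi(\xi-y)\,d\sigma(\xi)
  =\frac{1}{\pi}\im\int_{\mathcal{C}}\varphi(z-y)D(z)\,dz.
\end{equation*}
On $\mathcal{C}$ we have $|\varphi(z-y)|\le C_n(1+|z-y|)^{-n}y^{8t_2L}$ for every
$n$. The vertical part thus contributes $O(y^{-\infty})$. By \eqref{R'} the
horizontal part contributes $O(y^{c-8(t_1-t_2)L})+O(y^{-\infty})$.
Since $L$ is arbitrary, \eqref{equi} follows.

Conversely, assume \eqref{R} and let $t_1<T$. The function
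\begin{equation*}
  W(z)\eqdef D'(z)-\int\frac{d\sigma(\xi)}{(\xi-z)^2}
\end{equation*}
is holomorphic in the sector $|\arg z|\le\frac{\pi}{4}$, $|z|\ge3$, real on the
real axis, and polynomially bounded by \eqref{sub}. Take
$\eta\in C_c^{\infty}(-8T,8T)$ equal to $1$ on $[-8t_1,8t_1]$. For $\im z\ge1$,
the identity $(\xi-z)^{-2}=-\int_0^{\infty}\tau e^{i\tau(z-\xi)}d\tau$ gives
\begin{equation}
  \int\frac{d\sigma(\xi)}{(\xi-z)^2}
  =-\int_0^{\infty}\tau\eta(\tau)\hat\sigma(\tau)e^{i\tau z}d\tau
  -\bigl\langle\hat\sigma,\,\mathbf{1}_{\tau>0}\,\tau(1-\eta)e^{i\tau z}
  \bigr\rangle.
\end{equation}
The last term is a tempered distribution applied to a Schwartz function
supported in $\tau\ge8t_1$, so it is $O(|z|^ce^{-8t_1\im z})$ for some $c$.
Integration by parts shows that the first term is $P_n(1/z)+O(z^{-n})$ for every
$n$. The polynomial $P_n$ is real because
$\hat\sigma(-\tau)=\overline{\hat\sigma(\tau)}$. On the ray
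$\arg z=\frac{\pi}{4}$, both $D$ and $D'$ are $O(|z|^{-\infty})$ by \eqref{disc}.
Hence $W+P_n(1/z)=O(z^{-n})$ on this ray and, by reflection, on its mirror
image. By the Phragm\'en-Lindel\"of principle this holds in the whole sector.
Therefore
\begin{equation*}
  D'(z)=O(|z|^ce^{-8t_1\im z})+O(|z|^{-\infty})
  \qquad\bigl(0<\arg z\le\tfrac{\pi}{4},\ \im z\ge1\bigr).
\end{equation*}
Integrating vertically up to the ray $\arg z=\frac{\pi}{4}$, we get \eqref{R'}
in this region, with a larger $c$. In the remaining directions \eqref{R'}
follows from \eqref{disc}.

Finally we derive \eqref{dens} by a test function of Ingham's type \cite{ing}.
Let $\ell>\pi/(8T)$. There is $\eta\in C_c^{\infty}(-4T,4T)$ with
$\|\eta'\|_2<\ell\|\eta\|_2$. The function
\begin{equation}
  \varphi(\xi)\eqdef(\ell^2-\xi^2)|\hat\eta(\xi)|^2
\end{equation}
is admissible in \eqref{equi}, has a positive integral, and is non-positive for
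$|\xi|\ge\ell$. By \eqref{jost},
$d\rho^0_+=(\frac{2}{3\pi}+o(1))d\xi$ for large $\xi$. So \eqref{equi} gives
\begin{equation*}
  \lim_{y\to+\infty}\int_1^{\infty}\varphi(s^{3/2}-y)\,d\rho_+(s)
  =\frac{2}{3\pi}\int\varphi(\xi)\,d\xi>0.
\end{equation*}
For every large $y$, the support of $\rho_+$ thus contains a point $s$ with
$|s^{3/2}-y|<\ell$. Hence $\liminf r^{-3/2}n(r)\ge1/(2\ell)$, and \eqref{dens}
follows by letting $\ell\downarrow\pi/(8T)$.

\end{document}
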